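\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper,margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\let\Re\undefined\let\Im\undefined
\DeclareMathOperator{\Re}{Re}\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\artanh}{artanh}\DeclareMathOperator{\Tr}{Tr}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cc{\mathbf c}\def\eps{\varepsilon}\def\g{\mathsf g}

\title{Winding Numbers and Resonances on Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Polynomials in free Haar unitaries have algebraic Cauchy transforms. We study what happens under amalgamation, for the sum of the standard generators of a surface group and, more generally, for the adjacency operator of a regular hyperbolic tessellation $\{p,q\}$ with $p,q\ge6$. We prove that the Cauchy transform continues to infinitely many real poles $\lambda_0,\lambda_1,\dots$, which grow at least exponentially. The residue at $\lambda_m$ is $2m+1$ times the Euler characteristic per vertex, just as for the Laplacian of the hyperbolic plane. Hence the Cauchy transform is neither algebraic nor holonomic in any genus $\ge2$, and the zeta function of a finite quotient has the trivial zeros of Selberg's zeta function. The main tool is a closed system of equations for walks counted by winding number.
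\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The distribution of a selfadjoint noncommutative random variable $A$ is encoded in its Cauchy transform
\[
G(\lambda)=\operatorname{tr}\bigl((\lambda-A)^{-1}\bigr)=\sum_{n\ge0}\operatorname{tr}(A^n)\,\lambda^{-n-1}.
\]
For a sum of two free variables it can be found by subordination \cite{Biane}. Lehner and Szpojankowski \cite{LS} extended this method to $X+f(X)Yf^*(X)$ and used it to derive explicit algebraic equations for $G$ and recurrences for the moments. Such equations exist for all polynomials in free variables with algebraic Cauchy transforms \cite{Aomoto,SS,Anderson}.

Subordination also holds for freeness with amalgamation \cite{Voiculescu}, as does the method of \cite{LS}. Over an infinite dimensional algebra, however, it does not lead to a finite system of equations. The basic example is the surface group
\[
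\Gamma_\g=\langle a_1,b_1,\dots,a_\g,b_\g\mid[a_1,b_1]\cdots[a_\g,b_\g]\rangle=F_2*_\Z F_{2\g-2},\qquad \g\ge2 .
\]
The sum $A$ of the generators and their inverses splits into two summands with algebraic Cauchy transforms, free with amalgamation over $L(\Z)$. Gou\"ezel and Lalley \cite{GL} found the behaviour of $G$ at the edge of the spectrum and conjectured that $G$ is not algebraic, for this walk and for every symmetric walk of finite range. Related questions appear in \cite[Question~5.1]{BM} and \cite{AER}. Cogrowth series which are not holonomic are known for many amenable groups and for a product of two free groups \cite{GP,BM}. For surface groups we know of no published result of this kind. There are numerical bounds on the spectral radius \cite{Gouezel} and numerical studies of the density \cite{MV}, and $\ell^2$ eigenfunctions were excluded in \cite{Nachmias}.

In the present paper we follow $G$ far beyond the spectrum. The Cayley graph of $\Gamma_\g$ is the graph of the regular tessellation $\{4\g,4\g\}$. We treat every tessellation $\{p,q\}$ by $p$-gons, $q$ at each vertex, with
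\[
p,q\ge6 ,
\]
and we assume this throughout. Thus $A$ is the adjacency operator and $\operatorname{tr}(A^n)$ is the number of closed walks of length $n$ at a vertex. Let $\ell$ be the hyperbolic length of an edge and let
\[
\chi=1-\frac q2+\frac qp<0
\]
be the Euler characteristic per vertex. Our results fall into three parts.
\begin{enumerate}[(i)]
\item Counting walks by their winding number around a face gives a closed system of equations which contains $G$ (Proposition~\ref{prop:physical}).
\item The real solutions of this system form a curve with infinitely many degenerations, all of which we describe (Propositions~\ref{prop:compact} and~\ref{prop:path}).
\item Every second degeneration is a pole of $G$, and we compute its residue.
\end{enumerate}

\begin{theorem}\label{thm:main}
There are real numbers $\lambda_0=q$, $\lambda_1=q\cosh\ell$, $\lambda_2,\dots$, with $\lambda_m\ge e^{m/2}$ for large $m$, and analytic continuations $G_m$ of $G$, given near $\lambda_m$ by convergent Puiseux series, such that
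\[
\lim_{\lambda\to\lambda_m}(\lambda-\lambda_m)\,G_m(\lambda)=(2m+1)\chi\qquad(m\ge0).
\]
\end{theorem}

Such poles are called resonances. The theorem has an exact counterpart in the continuum. The regularized diagonal of the resolvent of the hyperbolic Laplacian at $\lambda=s(s-1)$ is $-\Gamma'(s)/(2\pi\Gamma(s))$, up to an additive constant. It has poles at $s=-m$, with residue $-(2m+1)/2\pi$ in the variable $\lambda$, and $-1/2\pi$ is the Euler characteristic per unit area. In the continuum this pattern comes from the representations of $PSL_2(\R)$. It persists on the lattice, where no continuous symmetry is left.

\begin{corollary}\label{cor:holonomic}
The function $G$ satisfies no nontrivial linear differential equation with polynomial coefficients. In particular it is not algebraic, and the moments satisfy no nontrivial linear recurrence with polynomial coefficients. This applies to $\Gamma_\g$ for every $\g\ge2$ and to $\langle a_1,\dots,a_\g\mid a_1^2\cdots a_\g^2\rangle$ for every $\g\ge3$.
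\end{corollary}

Now let $\Sigma$ be a closed surface obtained as the quotient of the tessellation by a torsion-free group of symmetries. Let $N_n$ be the number of non-contractible closed walks of length $n$ on the quotient graph, with marked starting point, and put $\mathcal Z(\lambda)=\exp\bigl(-\sum_n N_n\lambda^{-n}/n\bigr)$.

\begin{corollary}\label{cor:selberg}
The continuation of $\mathcal Z$ corresponding to $G_m$ vanishes at $\lambda_m$ to order $(2m+1)|\chi(\Sigma)|$ for $m\ge1$, and to order $|\chi(\Sigma)|+1$ for $m=0$.
\end{corollary}

These are the orders of the trivial zeros of Selberg's zeta function at $s=-m$ \cite{Hejhal}. Our method uses the full symmetry of the tessellation. It does not settle the conjecture of \cite{GL} for other step distributions, and it does not decide whether the spectral radius is transcendental.

Three ideas are borrowed. The use of rotations in Section~\ref{sec:winding} is modelled on Baxter's corner transfer matrices \cite{Baxter}. Twisting a planar Laplacian around a face is as in Kenyon's work \cite{Kenyon}. The continuation of an analytic arc through its singular points is due to Dancer, see \cite{BT}.

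Here is the plan of the paper. Section~\ref{sec:prelim} introduces the system of equations, and Section~\ref{sec:winding} derives it from the graph. Section~\ref{sec:compact} classifies the degenerations of its real solutions. Section~\ref{sec:path} continues the solutions through these degenerations. In Section~\ref{sec:poles} we compute the residues, estimate the poles and work out $\lambda_1$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Two facts from complex analysis}
The theorem of Earle and Hamilton \cite{EH} says that a holomorphic map from the open unit ball of a complex Banach space into the ball of radius $1/2$ has a unique fixed point. This point depends holomorphically on parameters.

We also use the following consequence of Puiseux's theorem. Let $\mathcal V$ be a complex analytic set near $\cc^0\in\R^d\subset\C^d$, invariant under conjugation. Then the real points $\cc\ne\cc^0$ near $\cc^0$ at which $\mathcal V$ is a one dimensional manifold form finitely many punctured arcs $\{\cc(r):0<|r|<r_0\}$. Each parametrization is real analytic and injective, with $\cc(0)=\cc^0$.

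\subsection{Configurations}
We use the variables
\[
t\in\C,\qquad\zeta=e^{2t},\qquad\sigma=\sinh t,\qquad S=\sigma^2,
\]
and write $h^*(t)=h(-t)$. A \emph{configuration} is a multiset $Z\subset\C/2\pi i\Z$, invariant under conjugation, which consists of two parts. The first is a real sequence $\gamma_1,-\gamma_2,\gamma_3,\dots$ with $0<\gamma_1<\gamma_2<\cdots$ and $\sum e^{-\gamma_j}<\infty$. The second consists of $2M$ \emph{extra points}, all in the half plane $s\Re\gamma<0$, where $s=\pm1$. Multiplying the real points in pairs, we put
\[
E(t)=\prod_{\gamma\in Z}\frac{\cosh\frac{t-\gamma}2}{\cosh\frac{t+\gamma}2},\qquad
P(t)=\prod_{\gamma\in Z}\frac{\sinh(\gamma-t)}{\sinh\gamma},\qquad
U(\sigma)=\prod_{\gamma\in Z}\Bigl(1-\frac\sigma{\sinh\gamma}\Bigr).
\]
Write $U(\sigma)=F(S)-2\sigma V(S)$. Then $F$ and $V$ are entire of order at most $1/2$. Let
\[
w=V/F,\qquad f=2\sigma w,\qquad X=P/F .
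\]
The function $X$ depends only on $\zeta$, and the addition theorems give
\begin{equation}\label{eq:basic}
\frac{1-f}{1+f}=\frac{E(t+i\pi)}{E(t)},\qquad X=(1-f)E,\qquad EE^*=1,\qquad XX^*=1-f^2 .
\end{equation}

Let $E_e$ be the part of the product $E$ coming from the extra points, and let $B=\bigcup_j(\gamma_{2j-1},\gamma_{2j})$. For an extra point put $\xi=\tanh(\gamma/2)$. For $t>0$ we have, with $T=\tanh(t/2)$,
\begin{equation}\label{eq:k}
k(t):=\log|E(t)|=\int_B\frac{\sinh t\,dx}{\cosh x+\cosh t}+s\sum_\xi\artanh\bigl(2Th_\xi(t)\bigr),\qquad h_\xi(t)=\frac{|\Re\xi|}{1+T^2|\xi|^2}.
\end{equation}
The integral equals $\log(E/E_e)$ in the strip $|\Im t|<\pi$. For $t>0$ it has derivative in $[0,1]$ and equals $|B\cap(0,t)|+O(1)$. For $B=(0,\infty)$ it equals $t$.

On the imaginary axis write $E(i\phi)=e^{i\kappa(\phi)}$ and $E(i\phi+i\pi)=e^{i\tilde\kappa(\phi)}$, with $\kappa(0)=\tilde\kappa(0)=0$. For $0<\phi\le\pi/2$,
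\begin{equation}\label{eq:kappa}
\kappa=\int_B\frac{\sin\phi\,dx}{\cosh x+\cos\phi}+s\sum_\xi\vartheta_\xi,\qquad
\tilde\kappa=-\int_B\frac{\sin\phi\,dx}{\cosh x-\cos\phi}+s\sum_\xi\vartheta_{1/\xi},
\end{equation}
where $\vartheta_\xi=\arg(1-u^2|\xi|^2+2iu|\Re\xi|)\in(0,\pi)$ and $u=\tan(\phi/2)$. Finally put
\[
\psi=\tfrac12(\kappa+\tilde\kappa),\qquad\Theta=\tfrac12(\kappa-\tilde\kappa),\qquad g=\tan\Theta .
\]
Then $f(i\phi)=ig(\phi)$ and $X(i\phi)=e^{i\psi}/\cos\Theta$. Thus $\psi$ is the argument of $P$, and $\psi(\pi/2)=s\pi M$.

\subsection{The winding equations}
Put $c_0=2/q\le1/3$ and $c_\infty=1-2/p\ge2/3$.

\begin{definition}\label{def:solution}
Let $N\ge0$, $m=\lfloor N/2\rfloor$, $M=\lceil N/2\rceil$ and $s=(-1)^{N+1}$. A configuration with these $M$ and $s$ is a \emph{solution of type $N$} if the following holds.
\begin{enumerate}[(i)]
\item We have $w(-1)>0$. The zeros of $FV$, called \emph{nodes}, are real and simple. The zeros $a$ and the poles $b$ of $w$ are ordered as
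\begin{align*}
&-1<b_1<\dots<b_m<a_m<\dots<a_1<0<b_0<a_0<\cdots&&(N\text{ even}),\\
&-1<b_0<b_1<\dots<b_m<a_m<\dots<a_1<a_0<\cdots&&(N\text{ odd}).
\end{align*}
In the second line only $a_0$ may be nonnegative among the displayed nodes. In both lines the final dots stand for positive nodes, alternately poles and zeros.

We identify a positive node $\sinh^2\tau$ with $\tau>0$. Let $\tau_1<\tau_2<\cdots$ be the positive nodes from the first positive pole on. Let $\tau_0$ be the node $a_0$ if $N$ is odd and $a_0>0$, and put $\tau_0=0$ otherwise. We require $\tau_{j-1}<\gamma_j<\tau_j$.
\item At positive zeros $E(\tau)=e^{c_0\tau}$, and at positive poles $E(\tau)=e^{c_\infty\tau}$. If $a_0=0$, then $k'(0)=c_0$.
\item At the negative nodes $a_j=-\sin^2\alpha_j$ and $b_j=-\sin^2\beta_j$, where $0<\alpha_j,\beta_j<\pi/2$,
\begin{equation}\label{eq:phases}
\psi(\alpha_j)=\frac2q(\alpha_j+s\pi j),\qquad
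\psi(\beta_j)=s\pi M-\frac\pi2+\beta_j-\frac2p(\beta_j+s\pi j).
\end{equation}
\end{enumerate}
\end{definition}

By (i) we have $\Theta(\alpha_j)=0$ and $\Theta(\beta_j)=(-1)^M\pi/2$. Hence
\begin{equation}\label{eq:kappanodes}
\kappa(\alpha_j)=\psi(\alpha_j),\qquad\kappa(\beta_j)\equiv\beta_j-\frac2p(\beta_j+s\pi j)\pmod{2\pi}.
\end{equation}
So every solution satisfies the \emph{winding equations}:
\begin{equation}\label{eq:W}
\frac{P^q-\zeta F^q}{(1-\zeta)V}\quad\text{and}\quad\frac{\zeta P^p-(1-\zeta)^pV^p}{F}\quad\text{are holomorphic in }\zeta\ne0 .
\end{equation}
Conditions (ii) and (iii) specify which $q$-th and $p$-th roots occur at the nodes. For a solution, $f=\pm1$ at every zero and pole of $E$.

Suppose only that the nodes are ordered as in (i) and that $E>0$ at the positive ones. Then $X$ changes sign in $(\tau_{j-1},\tau_j)$ for odd $j$, and in $(-\tau_j,-\tau_{j-1})$ for even $j$. So each of these intervals contains a point of $Z$. We call this the \emph{sign rule}. If there is a choice for $\gamma_j$, we take the largest.

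To a solution we attach the numbers
\begin{equation}\label{eq:lambdaG}
G=w(0)=\frac{f'(0)}2,\qquad\lambda=q+\frac{2-qk'(0)}{f'(0)} .
\end{equation}
The second is the value of $(X^q-\zeta)/((1-\zeta)w)$ at $\zeta=1$, so it is finite also for $a_0=0$.

\section{Winding numbers and the Cauchy transform}\label{sec:winding}

Fix $\lambda>q$ and a face. Let $v$ and $v'$ be consecutive vertices of the face in counterclockwise order. Give a walk of length $n$ the weight $\lambda^{-n-1}$. For $|\zeta|=1$, let $w(\zeta)$ be the sum of the weights of the closed walks at $v$, each multiplied by $\zeta$ to the power of its winding number around the face. Define $\eta(\zeta)$ in the same way from the walks from $v$ to $v'$, closing them with the edge $v'v$ to determine the winding number. Put
\[
X=1+(1-\zeta)\eta,\qquad f=2\sigma w .
\]
We will show that these functions come from a solution of type $0$.

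\subsection{Rotations}
Let $O$ be either the centre of the face or the vertex $v$. Remove $O$ and lift the graph to the universal covering of the punctured plane. The rotation about $O$ by $2\pi/p$, respectively $2\pi/q$, lifts to a map $R$ of infinite order. Let $o$ be a lift of $v$, respectively $v'$.

\begin{lemma}\label{lem:moments}
The total weight of the walks from $o$ to $R^no$ is $\int y^{|n|}\,d\mu(y)$. Here $\mu$ is a finite positive atomic measure on $[0,1)$, and the positions of its atoms are summable.
\end{lemma}
\begin{proof}
Add a vertex at the midpoint of each edge, and keep these midpoints when $v$ is removed. Consider the matrix with diagonal entries $\lambda+q$ at old vertices and $1$ at midpoints, and with entry $-1$ for each half edge. Its Schur complement on the old vertices is $\lambda$ minus the adjacency operator. It is therefore strictly positive, and the inverses of its principal submatrices decay exponentially off the diagonal.

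The rays $L_n$ from $O$ through $R^no$ and their bisectors are mirrors of the subdivided graph, and no edge crosses them. The Schur complement on $\bigcup L_n$ is block tridiagonal, with blocks $D$ and $-K$ independent of $n$. The entries of $K$ are sums over walks crossing one wedge. Cut these walks at their first and last visits to the bisector. This gives $K=C^TQC$, where $Q$ is the Green matrix of the wedge restricted to the bisector. Hence $K\ge0$. The distance from $x$ to $Rx$ grows linearly along $L_0$, so $K$ has finite trace.

For $|z|=1$ the Fourier series of our weights is
\[
\bigl\langle\delta_o,(D-(z+z^{-1})K)^{-1}\delta_o\bigr\rangle,
\]
and $D-2K$ is strictly positive. Write the eigenvalues of $D^{-1/2}KD^{-1/2}$ as $y/(1+y^2)$ with $0\le y<1$. Expanding in powers of $z$ proves the claim.
\end{proof}

Let $\mu$ and $\nu$ be the measures belonging to the face and to the vertex. In the first covering, the walks counted by $w$ and $\eta$ with winding number $n$ end at $R^{np}o$ and $R^{np+1}o$. Therefore
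\begin{equation}\label{eq:face}
w=\int\frac{(1-y^{2p})\,d\mu(y)}{(1-y^p)^2-4y^pS},\qquad
\eta=\int\Bigl(\frac y{1-y^p\zeta}+\frac{y^{p-1}}{\zeta-y^p}\Bigr)d\mu(y).
\end{equation}
In the second covering, an excursion from $v$ which leaves through $R^io$ and returns through $R^jo$ has winding number $\lceil j/q\rceil-\lceil i/q\rceil$. Cut the walks at their visits to $v$ and put $[y]=(1-y^q)/(1-y)$. We obtain
\begin{equation}\label{eq:vertex}
\begin{aligned}
\frac1w&=\text{const}-\int y[y]^2\Bigl(\frac\zeta{1-y^q\zeta}+\frac1{\zeta-y^q}\Bigr)d\nu(y),\\
\frac\eta w&=\int[y]\Bigl(\frac1{1-y^q\zeta}+\frac y{\zeta-y^q}\Bigr)d\nu(y).
\end{aligned}
\end{equation}
Thus $w$ and $\eta$ are meromorphic in $\zeta\ne0$, with zeros and poles of $w$ at positive $\zeta$. Comparing residues in \eqref{eq:face} and \eqref{eq:vertex} gives, with positive roots,
\begin{equation}\label{eq:gates}
\eta/w=\zeta^{-1/p}\ \text{ at the poles of }w,\qquad X=\zeta^{1/q}\ \text{ at the zeros of }w .
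\end{equation}

\subsection{Moving the flux}
\begin{lemma}\label{lem:det}
We have $XX^*=1-f^2$.
\end{lemma}
\begin{proof}
Put weights on the oriented edges, equal to $1$ on $vv'$ and $v'v$, whose product along a closed walk is $\zeta$ to the winding number. Call the resulting operator $A_\zeta$. Changing the weights of $vv'$ and $v'v$ to $\zeta^{-1}$ and $\zeta$ gives the operator $A'_\zeta$ of the neighbouring face.

The sum of $\zeta^{\text{winding number}}-1$ over all closed walks of length $n$ is finite, and by symmetry it is the same for both faces. Hence $\Tr({A'_\zeta}^n-A_\zeta^n)=0$ for all $n$, and
\[
\det\bigl(1-(\lambda-A_\zeta)^{-1}(A'_\zeta-A_\zeta)\bigr)=1 .
\]
This is a $2\times2$ determinant, and it equals $XX^*+4Sw^2$.
\end{proof}

\begin{proposition}\label{prop:physical}
For every $\lambda>q$ there is a solution of type $0$ for which the numbers \eqref{eq:lambdaG} are $G(\lambda)$ and $\lambda$.
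\end{proposition}
\begin{proof}
First, $w$ has infinitely many poles. Otherwise $\mu$ and $\nu$ have finitely many atoms. Then \eqref{eq:face} shows that $X$ is bounded at $\zeta=0$ and $\zeta=\infty$, and that
\[
\eta(0)=\int_{y>0}(y-y^{-1})\,d\mu\ne0 .
\]
By Lemma~\ref{lem:det}, $w$ vanishes at $\zeta=0$. So $\eta/w$ is unbounded there, contrary to \eqref{eq:vertex}.

By \eqref{eq:face}, $w$ is a Stieltjes function of $S$. Its poles and zeros interlace, starting with a pole, and $w=V/F$ with canonical products of order at most $1/p$ and $F(0)=1$. Also $f$ is a Pick function of $\sigma$. So $f^2=1$ has only real simple solutions, and the positive ones are points $\gamma_j\in(\tau_{j-1},\tau_j)$. By \eqref{eq:gates}, $X>0$ at the zeros of $w$ and $X/f<0$ at its poles. The sign rule and Lemma~\ref{lem:det} show that the zeros of $X$ are exactly $\gamma_1,-\gamma_2,\dots$.

Take these points as the configuration $Z$. By Hadamard's theorem $F-2\sigma V=U$. The function $XF$ has order less than one at $\zeta=0$ and $\zeta=\infty$ by \eqref{eq:face}, so $XF=\zeta^nP$ for an integer $n$. At a zero $\tau$ of $w$ we get $c_0\tau=2n\tau+k(\tau)$. As $0\le k(\tau)\le\tau$, this forces $n=0$. Now \eqref{eq:gates} is condition (ii) of Definition~\ref{def:solution}.

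At $\zeta=1$ we have $w=G(\lambda)$ and $\lambda w-q\eta=1$. Differentiating $X=(1-f)E$ at $t=0$ gives $-2\eta=k'(0)-f'(0)$, and \eqref{eq:lambdaG} follows.
\end{proof}

\section{Degenerations of real solutions}\label{sec:compact}

In this section $N$ is fixed. Constants, including those hidden in $\lesssim$ and $\asymp$, may depend on $N$, $p$ and $q$. Limits refer to a sequence of solutions of type $N$. We suppress its index and pass to subsequences freely.

\subsection{Positive nodes}
\begin{lemma}\label{lem:positive}
\begin{enumerate}[(i)]
\item For a positive node $\tau\le R$, the zeros and poles of $E_e$ have distance at least $c(R)\tau$ from $\pm\tau$. Two nodes cannot have a common limit in $(0,\infty)$.
\item There is $R_0$ such that all extra points have $|\Re\gamma|\le R_0$, except possibly one point $-\gamma_0\in(-\tau_0,0)$.
\item If $\tau_{j-1}>R_0+1$, or if $N=0$, then $\tau_j\ge2\tau_{j-1}-C$ and $\gamma_{j+1}-\gamma_j\ge c\tau_j-C$.
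\end{enumerate}
\end{lemma}
The exceptional point in (ii) contributes to $E$ exactly as an interval $(0,\gamma_0)$ of $B$ would. From (iii) on, when estimating $E$ at large $t$ or taking limits, we include it in $B$.

\begin{proof}
(i) Both $k(\tau)$ and the integral in \eqref{eq:k} lie in $[0,\tau]$, so the sum in \eqref{eq:k} is at most $\tau$. Each factor of $E_e$ has the form $\sinh\frac{z-t}2/\sinh\frac{z+t}2$, and its modulus at $\tau$ lies in $[e^{-\tau},e^\tau]$. This gives the first claim. Hence $k$ is uniformly Lipschitz near the nodes in a compact part of $(0,\infty)$. On the other hand, $k(t)/t$ changes by $c_\infty-c_0$ between adjacent nodes.

(ii) Write $w=w_0\rho$, where $w_0$ is a Stieltjes function and $\rho$ is a product of $M$ factors $(S-a)/(S-b)$ with $a,b\in[-1,0]$. If $\tau_0>0$, we put $(S-a_0)/S$ into $w_0$. In the first quadrant,
\[
\arg\sigma\le\arg(\sigma w_0)\le\pi-\arg\sigma,\qquad\arg\rho=O(|\sigma|^{-2}\arg\sigma)
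\]
for large $|\sigma|$. So for large $|\sigma|$ the solutions of $f^2=1$ are real, and $f$ is strictly monotone between nodes.

Let $t_1\in(\tau_{j-1},\tau_j)$ be such a large solution. The corresponding point of $Z$ is $(-1)^{j+1}t_1$ or $(-1)^jt_1+i\pi$. In the first case $t_1=\gamma_j$. In the second case $\gamma_j$ is bounded and $s=(-1)^{j+1}$. Then \eqref{eq:k} gives $k(\tau_j)\le C-t_1$ for even $j$, and $k(\tau_j)\ge\tau_j+t_1-C$ for odd $j$. Both are impossible for large $t_1$. A large solution in $(0,\tau_0)$ gives the exceptional point.

(iii) Beyond $R_0+1$ the sum in \eqref{eq:k} is bounded, so $k(t)$ and $t-k(t)$ increase up to a bounded error. The first inequality follows from $c_\infty\ge2c_0$ and $1-c_0\ge2(1-c_\infty)$. Comparing $k$ at $\tau_{j-1}$ and $\tau_{j+1}$ shows that $\gamma_{j+1}-\gamma_j$ is $c_0$ or $1-c_\infty$ times $\tau_{j+1}-\tau_{j-1}$, up to a bounded error.
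\end{proof}

\begin{lemma}\label{lem:zero}
\begin{enumerate}[(i)]
\item Let $N$ be even and $\tau_1\to0$. Then eventually $\tau_2>2$, and $\alpha_1\lesssim\tau_1$ if $m\ge1$.
\item Let $N$ be odd. Then $\tau_1$ is bounded away from $0$, and $a_0$ and $b_0$ cannot both tend to $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $B^c=(0,\infty)\setminus B$. The equation $\tau_1-k(\tau_1)=2\tau_1/p$ gives
\[
\int_{B^c}\frac{dx}{1+\cosh x}+\sum_\xi h_\xi(\tau_1)\le\frac13+o(1).
\]
Each $h_\xi$ decreases, and $\artanh(2Th)\le h\sinh t$ for $h\le1/2$. Hence $t-k(t)\le(\frac13+o(1))\sinh t$ for $t\ge\tau_1$. Since $\tau_2-k(\tau_2)\ge\frac23\tau_2$ and $\sinh2<4$, we get $\tau_2>2$.

As $(\gamma_2,\tau_2)\subset B^c$, we have $\tanh(\tau_2/2)-\tanh(\gamma_2/2)\le\frac13+o(1)$. Thus $\tanh(\gamma_2/2)>\frac25$. At $\phi=\alpha_1$ we have $\tilde\kappa=\psi$, so \eqref{eq:phases} and \eqref{eq:kappa} give
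\[
\frac{\pi-\phi}3\ge\int_{\gamma_1}^{\gamma_2}\frac{\sin\phi\,dx}{\cosh x-\cos\phi}
=\Bigl[2\arctan\bigl(\tanh\tfrac x2\cot\tfrac\phi2\bigr)\Bigr]_{\gamma_1}^{\gamma_2}
\ge\frac25(\pi-\phi)-\gamma_1\cot\frac\phi2 .
\]
Therefore $\alpha_1\lesssim\gamma_1<\tau_1$.

(ii) Put $k_0=\int_B(1+\cosh x)^{-1}dx$. If $\tau_1\to0$, then $c_\infty=k_0+\sum h_\xi(\tau_1)+o(1)$. If $a_0\ge0$, then likewise $c_0=k_0+\sum h_\xi(\tau_0)+o(1)$, which is impossible because $h_\xi$ decreases.

If $a_0<0$, then $\kappa(\alpha_0)=c_0\alpha_0\le\pi/6$. So at $\phi=\alpha_0$ we have $\vartheta_\xi\ge\frac2\pi\tan\vartheta_\xi\ge\frac2\pi\phi\,h_\xi(0)$. By \eqref{eq:kappa}, $k_0+\sum h_\xi(0)\le\frac\pi2c_0<c_\infty$, again a contradiction.

For the last claim we count the extra points with $|\xi|>1$. These are the extra points with $\Re\sinh\gamma>0$; let $n_+$ be their number. Continue $\Theta=-\arg U$ along $\sigma=iy$ to $y=\infty$. The points $\pm\gamma_j$ contribute an angle in $(0,\pi/2)$, and the contribution of the extra points tends to $\pi(n_+-M)$. Beyond $\beta_0$ the function $g$ is positive and finite. So there $\Theta\in(0,\pi/2)$ for even $M$, and $\Theta\in(-\pi,-\pi/2)$ for odd $M$. Hence $n_+=2\lfloor M/2\rfloor$, and $\kappa(\beta_0)=\pi n_++c_\infty\beta_0$.

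Omit these $n_+$ points from $E$, and let $k_1$ be the logarithm of what remains. It is uniformly bounded near $t=0$. Each omitted point contributes less than $\pi$ to $\kappa$, so $b_0\to0$ implies $k_1'(0)\ge c_\infty-o(1)$. All omitted contributions to $\kappa$ and $k$ are positive, so $a_0\to0$ implies $k_1'(0)\le c_0+o(1)$.
\end{proof}

\subsection{Negative nodes}
By the two lemmas, compact sets contain a bounded number of nodes. Put $\Lambda=w(-2)>0$, so that
\begin{equation}\label{eq:product}
w(S)=\Lambda\prod_a\frac{a-S}{a+2}\prod_b\frac{b+2}{b-S} .
\end{equation}
We may assume that $\Lambda$, the nodes and the points of $Z$ converge, possibly to infinity. Away from the limits of the nodes and from $t\in i\pi\Z$, the quotient $f/\Lambda$ tends to a finite nonzero limit. In $|\Im t|<\pi$, outside a finite set, $E$ tends to a meromorphic function $E_\infty$. Let $\kappa_\infty$ be a continuous argument of $E_\infty(i\phi)$.

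\begin{lemma}\label{lem:flat}
Let $I\subset[0,\pi/2]$ be intervals on which $|g|$ tends uniformly to $0$ or uniformly to $\infty$. Then the oscillations of $\kappa-\kappa_\infty$ and $\psi-\kappa_\infty$ on $I$ tend to $0$.
\end{lemma}
\begin{proof}
The oscillation of $\Theta$ tends to $0$, so it is enough to treat $\kappa$. Consider the factors of $E_e$ whose zeros approach the segment $[-i\pi/2,i\pi/2]$. Their product tends to $\pm1$ outside a finite set, and the rest of $E$ converges uniformly near the segment. So it suffices to show that $iI$ subtends an angle $o(1)$ at every such zero or pole $z$.

Suppose not, and let $y=|\Re z|$. Then there is $\phi\in I$ with $|i\phi-z|\lesssim y$ such that $i\phi$ has distance $\gtrsim y$ from all zeros and poles of $f$. The point $z$ also has distance $\gtrsim y$ from them. This is clear for the imaginary ones and follows from Lemma~\ref{lem:positive}(i) for the real ones. By \eqref{eq:product}, $|g(\phi)|\asymp|f(z)|=1$, a contradiction.
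\end{proof}

The next lemma is where negative curvature, in the form $c_\infty>c_0$, enters decisively.

\begin{lemma}\label{lem:collision}
Let $x=\phi$, or let $x=(\phi-\phi_0)/\eps$ with $\phi_0\in\{0,\pi/2\}$ and $\eps\to0$. Suppose that $g$, as a function of $x$, converges outside a discrete set to a nonzero meromorphic function. Let $x_0$ be a real point other than those corresponding to $\phi=0$ and $\phi=\pi/2$. If $\phi_0=0$, assume that $\alpha_0$ and $\beta_0$ do not tend to $x_0$. Then at most one of the $\alpha_j,\beta_j$ tends to $x_0$.
\end{lemma}
\begin{proof}
Suppose that $d$ zeros and $d'$ poles tend to $x_0$, with $d+d'\ge2$. All these zeros lie to the left of all these poles.

Let $d>d'$, and let $I$ be the interval between the first two zeros. Pair each pole with a zero other than the first. Each resulting quotient has modulus at most one on $I$, so $g\to0$ on $I$. But $\psi$ changes by $\pm2\pi/q+o(1)$ along $I$, contrary to Lemma~\ref{lem:flat}. The case $d<d'$ is treated in the same way, using the last two poles.

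Let $d=d'$. The nodes concerned are those with $m-d<j\le m$. If $\phi_*$ is their limit in the variable $\phi$, then \eqref{eq:phases} gives
\begin{equation}\label{eq:excess}
s\sum_j\bigl(\psi(\beta_j)-\psi(\alpha_j)\bigr)\longrightarrow\frac\pi2d^2+(c_\infty-c_0)\sum_j(\pi j+s\phi_*)>\frac\pi2d^2 .
\end{equation}
We compute the left side in another way. The equation $g^2=-1$ has $d$ solutions $z_l$ near $x_0$ in the upper half plane. These points, or else their conjugates, are the zeros of $P$ near $x_0$. So the left side of \eqref{eq:excess} is $\sum_l\theta(z_l)+o(1)$, where $\theta(z)$ is the sum of the angles subtended at $z$ by the intervals $[\alpha_j,\beta_j]$.

In a small half disc around $x_0$, a branch of $-\arg(\pm g)$ is close to $0$ on the semicircle. On the diameter it takes the successive values $0,\pi,\dots,d\pi,\dots,\pi,0$. At the points $z_l$ it differs from $\theta$ by $o(1)$. For $1\le l\le d$ its level curve of height $(l-\frac12)\pi$ joins a zero of $g$ to a pole, and so contains a solution of $g^2=-1$. This accounts for all the $z_l$. Hence $\sum\theta(z_l)\to\frac\pi2d^2$, contrary to \eqref{eq:excess}.
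\end{proof}

\subsection{The possible limits}
\begin{proposition}\label{prop:compact}
Every sequence of solutions of type $N$ has a subsequence with one of the following properties.
\begin{enumerate}[(a)]
\item $N=0$ and $\gamma_1\to\infty$.
\item It converges to a solution of type $N$.
\item It converges to a \emph{collapse of degree $n=2M>0$} at $\phi_0=\pi/2$. This means that all negative nodes tend to $-1$.
\item It converges to a \emph{collapse of degree $n=2m+1$} at $\phi_0=0$. This means that $b_0$ and the nodes $a_j,b_j$ with $j\ge1$ tend to $0$.
\end{enumerate}
In (c) and (d) the other nodes have distinct limits in $(0,\infty)$, and $\Lambda\asymp1$. There are scales $\eps\to0$, with $\eps\asymp|b_0|$ in (d), such that $g(\phi_0+\eps x)$ tends to a rational function of degree $n$ with simple real zeros and poles. Exactly $n$ points $\gamma\in Z$ tend to $i\phi_0$ modulo $i\pi$. For these, reduced modulo $i\pi$, the quotients $(\gamma-i\phi_0)/\eps$ have finite limits in the half plane $s\Re z<0$.
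\end{proposition}

Thus a collapse of degree $n$ is approached by solutions of type $n-1$ or $n$.

\begin{proof}
\emph{Step 1: nodes tending to infinity.}
Let $\tau$ be the first node tending to $\infty$, if there is one. Suppose that $\tau$ is a zero and that $\Lambda$ is bounded. By \eqref{eq:product} and interlacing, $|f|\lesssim1/\sigma$ on $[R,\tau]$ for a large fixed $R$. So this interval lies outside $B$, and $k(\tau)=O(1)$, which is false.

Similarly, if $\tau$ is a pole and $\Lambda\gtrsim1$, then $|f|\gtrsim\sigma$ on $[R,\tau)$ and $k(\tau)=\tau+O(1)$, which is false. Hence $\Lambda\to\infty$ if $\tau$ is a zero, and $\Lambda\to0$ if $\tau$ is a pole.

\emph{Step 2: the limit $E_\infty$ when $\Lambda\to0$ or $\Lambda\to\infty$.}
By \eqref{eq:basic}, $E_\infty$ in the first case, and $e^{-t}E_\infty$ in the second, is a meromorphic function of $\zeta$. A zero or pole in $|\Im t|\le\pi/2$ is a limit of points with $|f|=1$, so it is $0$ or a limit of nodes. It cannot be imaginary, since $|E_\infty|=1$ on that axis. It cannot be real, by Lemma~\ref{lem:positive}(i). Moreover $1\lesssim|E_\infty|\lesssim|e^t|$ in this strip for large $\Re t$. Therefore
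\[
E_\infty=\pm1\ \text{ if }\Lambda\to0,\qquad E_\infty=\pm e^t\ \text{ if }\Lambda\to\infty .
\]
In particular, every positive node tends to $0$ or $\infty$.

\emph{Step 3: $\Lambda\to0$ gives (a).}
By Steps 1 and 2 and Lemma~\ref{lem:zero}, $\tau_1\to\infty$ and $\tau_0\to0$. For $N=0$ this is (a). For even $N>0$, the inequalities $|S-a_j|\le|S-b_j|$ give $|g|\lesssim\Lambda$ on $[0,\alpha_1]$. This contradicts Lemma~\ref{lem:flat}, because $\kappa(\alpha_1)\le-\pi/q$.

Let $N$ be odd. If $a_0<0$, the same argument on $[0,\alpha_0]$ gives $\alpha_0\to0$. So $a_0\to0$ in any case, and $b_0\not\to0$ by Lemma~\ref{lem:zero}. If $m\ge1$ and $\alpha_1\to0$, then $|g|\lesssim\Lambda$ on $[0,\alpha_1]$, a contradiction as before. Otherwise no pole tends to $0$. Then $E\to1$ uniformly near $t=0$, contrary to the equation at $a_0$.

\emph{Step 4: the case $b_0\to0$, $\Lambda\gtrsim1$.}
Put $\eps=|b_0|/\Lambda$. By Lemma~\ref{lem:zero}, $a_0$ is positive and bounded away from $0$. For $S\in[-1,0]$ and for small complex $S$,
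\begin{equation}\label{eq:nearzero}
|f|\asymp\frac{\Lambda|\sigma|}{|S-b_0|}\prod_{j=1}^m\Bigl|\frac{S-a_j}{S-b_j}\Bigr| .
\end{equation}
Let $m\ge1$. We claim that $\beta_1\to0$. For odd $N$ this is clear, so let $N$ be even and $\beta_1\gtrsim1$. If $\Lambda\to\infty$, then $|g|\to\infty$ on $[\beta_1,\pi/2]$. But $\psi-\phi$ changes by at least $\pi/p$ along this interval, contrary to Lemma~\ref{lem:flat}. If $\Lambda$ is bounded, then $|g|\lesssim\alpha_1^3/b_0\to0$ on $[0,\alpha_1]$ by Lemma~\ref{lem:zero}(i). This again contradicts Lemma~\ref{lem:flat}.

Next, $\beta_1\lesssim\eps$. Indeed, by \eqref{eq:nearzero} we have $|g|\gtrsim\min(\Lambda/\phi,\phi/\eps)$ for $\phi\ge\beta_1$. If $\beta_1/\eps\to\infty$, apply Lemma~\ref{lem:flat} to $[\beta_1,\delta]$, where $\delta\to0$ slowly. It gives $E(i\beta_1)\to E_\infty(0)=\pm1$, contrary to \eqref{eq:kappanodes}.

Now let $m\ge0$. By \eqref{eq:nearzero}, all solutions of $f^2=1$ which tend to $0$ are $O(\eps)$. Let $t_0$ be a small solution of $\sinh^2t_0=b_0$. The factors of $E_e$ whose zeros tend to $0$ have product $\pm1+O(\eps/|t_0|)$ at $t_0$. Since $E(t_0)=e^{c_\infty t_0}$, we obtain
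\[
c_\infty=(\log E_\infty)'(0)+O(1/\Lambda)+o(1).
\]
By Step 2 this excludes $\Lambda\to\infty$. So $\Lambda\asymp1$.

If $m\ge1$, then $|g|\lesssim\alpha_1/\eps$ on $[0,\alpha_1]$, so $\alpha_1\gtrsim\eps$ by Lemma~\ref{lem:flat}. Thus $\alpha_j\asymp\beta_j\asymp\eps$ for $j\ge1$, and by Lemma~\ref{lem:collision} their rescaled limits are distinct. The limit of $g(\eps x)$ has degree $2m+1$ and does not take the values $\pm i$ on the real line. This gives $2m+1$ points of $Z$ at scale $\eps$. They lie on the side of the extra points, since the points $\pm\gamma_j$ on the other side have modulus $\gg\eps$. Together with Step 1 and Lemma~\ref{lem:positive} this is (d).

\emph{Step 5: $\Lambda\to\infty$ is impossible.}
By Step 4 it suffices to show that $b_0\to0$. For even $N$ this follows from Steps 1 and 2. For odd $N$ these steps give $a_0\to\infty$. If $\beta_0\gtrsim1$, then $|g|\to\infty$ on $[\beta_0,\pi/2]$, while $\psi-\phi$ changes by $2\beta_0/p$ there. This contradicts Lemma~\ref{lem:flat}.

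\emph{Step 6: the case $\Lambda\asymp1$, $b_0\not\to0$.}
All nodes have finite limits, and the positive limits are distinct. If $m\ge1$, then $|g|\lesssim\alpha_1$ on $[0,\alpha_1]$, so $\alpha_1\not\to0$. By Lemma~\ref{lem:collision}, no two of the $\alpha_j,\beta_j$ have a common limit in $(0,\pi/2)$.

If no node tends to $-1$, then $f$ converges in the spherical metric. Since $1-f^2\ge1$ on the imaginary axis, the extra points stay away from it, and we have (b).

Otherwise suppose that more poles than zeros tend to $-1$. Pairing zeros with poles shows that $|g|\to\infty$ between the last $\beta_j$ and $\pi/2$. There $\psi$ changes by $\pm\pi/p+o(1)$, contrary to Lemma~\ref{lem:flat}. By the ordering of the nodes, all $M$ poles and $M$ zeros therefore tend to $-1$. Let $\eps$ be the distance from $\pi/2$ to the smallest $\alpha_j$. In the variable $x=(\phi-\pi/2)/\eps$, the argument just given shows that no node tends to $0$. Lemma~\ref{lem:collision} shows that the limits are distinct. This is (c).
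\end{proof}

\section{Analytic continuation}\label{sec:path}

\subsection{Reduction to finitely many equations}
Let $Z^0$ be a solution or a collapse, and let $J$ be a large even integer. For $Z$ near $Z^0$, call the points with $|\Re\gamma|\le\gamma_J$ the \emph{head} of $Z$. Encode the head by the coefficient vector $\cc$ of the monic polynomial with roots $e^\gamma$. We allow $\cc$ and the $\gamma_j$ to be complex.

\begin{lemma}\label{lem:tail}
Near $\cc^0$ there are holomorphic functions $\gamma_j(\cc)$, $j>J$, real for real $\cc$, with the following property. The nodes of the resulting $Z$ beyond $\gamma_J$ are simple, there is one, $\tau_j$, between $\gamma_j$ and $\gamma_{j+1}$, and they satisfy Definition~\ref{def:solution}(ii). Every sequence of solutions of bounded type converging to $Z^0$ is eventually of this form. For type $0$ the same holds with $J=1$ and all large $\gamma_1$.
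\end{lemma}
\begin{proof}
Suppose that the gaps $\Re(\gamma_{j+1}-\gamma_j)$, $j\ge J-1$, exceed a large number $L$ and grow geometrically. Put $\delta=e^{-L/2}$ and $\sigma_j=(-1)^{j+1}\sinh\gamma_j$. The nodes solve $U(\sigma)=\pm U(-\sigma)$. For $|\sigma|\ge|\sigma_J|$ this is possible only if $|\sigma_j|\ll|\sigma|\ll|\sigma_{j+1}|$ for some $j$. There the equation reads
\[
\sum_{|\Re\gamma|\le\Re\gamma_j}\artanh\frac{\sinh\gamma}\sigma+\sum_{i>j}\artanh\frac\sigma{\sigma_i}=0 .
\]
The terms $\sigma_j/\sigma$ and $\sigma/\sigma_{j+1}$ dominate. By Rouch\'e's theorem there is exactly one node, and $\tau_j=\frac12(\gamma_j+\gamma_{j+1})+O(\delta)$.

Let $u_j$ be $(-1)^{j+1}$ times the sum of the points of $Z$ up to $\pm\gamma_j$, with the branch that is real for real $\cc$. Then $\gamma_j=u_{j-1}+u_j$. Up to $O(\delta)$, the logarithm of $E(\tau_j)$ is $u_j$ for even $j$ and $\tau_j-u_j$ for odd $j$. So the equation at $\tau_j$ becomes
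\begin{equation}\label{eq:recursion}
u_{j+1}=(n_j-2)u_j-u_{j-1}+e_j .
\end{equation}
Here $n_j=q$ for even $j$ and $n_j=p$ for odd $j$, and $e_j=O(\delta)$ is holomorphic in all the data.

By Lemma~\ref{lem:positive}(iii) we may choose $J$ so that $u_J>u_{J-1}>L$ at $\cc^0$. For $\cc$ near $\cc^0$ and any $e$ in the unit ball of $\ell^\infty$, define the $u_j$ by \eqref{eq:recursion}. Then $\Re u_{j+1}\ge2\Re u_j$, so the gaps behave as assumed. Recomputing the errors $e_j$ defines a holomorphic map into a ball of radius $O(\delta)$, and the Earle--Hamilton theorem gives a unique fixed point. Solutions near $Z^0$ have large gaps by Lemma~\ref{lem:positive}(iii), so they are given by this fixed point. For type $0$, start from $u_0=0$ and $u_1=\gamma_1$.
\end{proof}

Multiply $P$, $F$ and $V$ by the product of $\sinh\gamma$ over the head, so that they are holomorphic in $\cc$. The winding equations \eqref{eq:W} in the annulus $|\Re t|\le\gamma_J$ are equivalent to the vanishing of a family of contour integrals. They therefore define a complex analytic set $\mathcal V$ near $\cc^0$. By the uniqueness in Lemma~\ref{lem:tail}, different choices of $J$ give biholomorphic germs.

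Call a solution \emph{regular} if $\mathcal V$ is a one dimensional manifold near it. The solutions of type $0$ with large $\gamma_1$ form a single arc of regular solutions, parametrized by $\gamma_1$. We call it the \emph{initial arc}.

\subsection{Passing through a collapse}
\begin{lemma}\label{lem:crossing}
Let $\cc(r)$ be a real analytic arc in $\mathcal V$ with $\cc(0)=\cc^0$. Suppose that $\cc(r)$ is a solution of type $N$ for a sequence $r\to0$. Then $\cc(r)$ is a solution for all small $r\ne0$. Its type is $N$ if $Z^0$ is a solution, and $n-1$ or $n$ if $Z^0$ is a collapse of degree $n$.
\end{lemma}
\begin{proof}
Simple real nodes remain simple and real. By \eqref{eq:W} and continuity they keep their equations. The condition on the points of $Z$ is preserved by the sign rule, since no point crosses the imaginary axis. This settles the first case, and it deals with the nodes away from $\phi_0$ in the second.

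For a collapse, let $\eps(r)$ be the sum of the real parts of the $n$ collapsing points. It is analytic in $r$. Along the given sequence it is comparable to the scale in Proposition~\ref{prop:compact}, because all these real parts have one sign.

Consider the monic polynomials whose roots are the quotients $(\gamma-i\phi_0)/\eps$ for the points near $i\phi_0$, respectively $(\gamma-i\phi_0-i\pi)/\eps$ for the points near $i\phi_0+i\pi$. Their coefficients are meromorphic in $r$ and bounded along a sequence. Hence they are holomorphic at $r=0$. It follows that $g(\phi_0+\eps x)$ and $\psi(\phi_0+\eps x)-\psi(\phi_0)$ have the same limits as $r\to0$ from either side.

So the collapsing nodes are real and simple on both sides, and they are ordered as before. For $\phi_0=0$ there is one more node, $b_0$. The sum of the small zeros of $F$ is analytic in $r$ and equals $b_0+O(\eps^2)$. Hence $b_0/\eps$ has a finite nonzero limit. As $|b_0|^{1/2}\gg|\eps|$, the function $E$ tends to $1$ at this node.

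If $\eps$ keeps its sign, so that the collapsing points stay in their half plane, the type is unchanged. Otherwise these points pass to the other half plane. The limits of $\psi$ at the collapsing negative nodes, other than $b_0$ in case (d), then change sign, and in case (d) so does $b_0$.

This is exactly the relation between the types $n-1$ and $n$ in \eqref{eq:phases}. For $\phi_0=\pi/2$ the limits at the $j$-th zero and pole, $1\le j\le M$, are
\[
s\,\frac{(2j-1)\pi}q\qquad\text{and}\qquad s\Bigl(\pi M-\frac{(2j-1)\pi}p\Bigr),
\]
where for the odd type we have raised the indices by one. For $\phi_0=0$ and $1\le j\le m$ they are
\begin{equation}\label{eq:oddlimits}
s\,\frac{2\pi j}q\qquad\text{and}\qquad s\Bigl(\frac{n\pi}2-\frac{2\pi j}p\Bigr),
\end{equation}
and $\psi(\beta_0)\to n\pi/2$ for the odd type. By \eqref{eq:W}, these limits determine the equations \eqref{eq:phases} exactly. The sign rule locates the points $\pm\gamma_j$ of the new type. Counting the points in each half plane shows that the remaining ones lie on the required side.
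\end{proof}

\begin{proposition}\label{prop:path}
The analytic continuation of the initial arc passes through a collapse of every degree $n\ge1$. Along it, the pair \eqref{eq:lambdaG} is an analytic continuation of $(G(\lambda),\lambda)$.
\end{proposition}
\begin{proof}
Fix $N$, and consider the closure of the set of regular solutions of type at most $N$. By Proposition~\ref{prop:compact} it becomes compact when the initial arc is removed. By Lemmas~\ref{lem:tail} and~\ref{lem:crossing} and Puiseux's theorem, it is locally a finite union of half arcs. So it is a finite graph with one infinite edge, the initial arc.

At each vertex every half arc has a distinguished continuation, namely the other half of its analytic arc. This continuation consists of regular solutions. Follow these continuations, starting along the initial arc.

The rule is reversible, and it never pairs a half arc with itself. So no edge is used twice, in either direction. The path must therefore leave the finite graph, that is, reach type $N+1$. The type changes only at a collapse, between $n-1$ and $n$ for degree $n$. This proves the first claim.

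The functions \eqref{eq:lambdaG} are meromorphic in the local parameter at every point of the path. The solutions of Proposition~\ref{prop:physical} have $w(0)\to0$ as $\lambda\to\infty$. By Proposition~\ref{prop:compact}, for large $\lambda$ they lie on the initial arc, and they form an uncountable subset of it. The second claim now follows from the identity theorem. We make small complex detours around the poles and around the critical points of $\lambda$.
\end{proof}

\section{Non-algebraic Cauchy transforms}\label{sec:poles}

\subsection{The residues}
Fix a collapse of degree $n=2m+1$ on the path of Proposition~\ref{prop:path}, with local parameter $r$. Let $\hat g(x)$ and $s\hat\psi(x)$ be the limits of $g(|\eps|x)$ and $\psi(|\eps|x)$. Then $G=f'(0)/2\asymp1/|\eps|$. Since $k'(0)-f'(0)=X'(0)$, formula \eqref{eq:lambdaG} shows that $\lambda$ tends to
\begin{equation}\label{eq:lambdam}
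\lambda_m=q\,\hat\psi'(0)/|\hat g'(0)| .
\end{equation}
Here we used that $\psi'(0)$ and $g'(0)$ have opposite signs. Indeed, their quotient has the same limit from both sides of the collapse, and near a collapse $g'(0)$ has the sign of $b_0$, which is $-s$.

\begin{proposition}\label{prop:residue}
We have $(\lambda-\lambda_m)G\to(2m+1)\chi$ as $r\to0$.
\end{proposition}
\begin{proof}
Let a dot denote $\partial/\partial r$, write $k=\log E$, and put
\[
\Omega(t)=\dot k\,\frac{f'}f-k'\,\frac{\dot f}f .
\]
This function has no poles at the zeros and poles of $E$, because $f=\pm1$ there for all $r$. At a zero or pole $t=\nu(r)\ne0$ of $f$, its residue is $\pm\frac d{dr}k(\nu)$. By the winding equations this equals $c_0\dot\nu$ at a zero and $-c_\infty\dot\nu$ at a pole.

Integrate $\Omega(t)/t$ over a small fixed circle around $0$. The integral stays bounded as $r\to0$. Let $\eps$ vanish to order $e$ at $r=0$. Inside the circle there are $2m$ nonzero zeros and $2m$ poles of size $|\eps|$, and two poles of size $|\eps|^{1/2}$. Hence
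\[
\Omega(0)=\frac er\bigl((2m+1)c_\infty-2mc_0+o(1)\bigr).
\]
Differentiating \eqref{eq:lambdaG} gives
\[
G\dot\lambda=-\frac q2\,\Omega(0)-\frac{\dot G}G=\frac er\bigl((2m+1)\chi+o(1)\bigr).
\]
Since $G$ has a pole of order $e$ in $r$, integration proves the claim.
\end{proof}

\subsection{Growth of the poles}
We drop the hats and change the sign of $g$ if necessary. Then $g=V/F$, where now
\[
V(x)=vx\prod_{j=1}^m(1-x^2/\alpha_j^2),\qquad F(x)=\prod_{j=1}^m(1-x^2/\beta_j^2),
\]
with $v>0$ and $0<\alpha_1<\dots<\alpha_m<\beta_m<\dots<\beta_1$. Let $P$ be the polynomial with zeros in the lower half plane, $P(0)=1$ and $|P|^2=F^2+V^2$ on $\R$. Then $\psi=-\arg P$, and by \eqref{eq:oddlimits}
\begin{equation}\label{eq:limitphases}
\psi(\alpha_j)=2\pi j/q,\qquad\psi(\beta_j)=n\pi/2-2\pi j/p .
\end{equation}

The zeros of $F+iV$ are zeros of $P$ or their conjugates. Hence $\Theta=\arg(F+iV)$ satisfies $|\Theta'|\le\psi'$. If equality holds at one point, then $\Theta=\psi$ identically. This happens for $m=0$. It does not happen for $m\ge1$, since $\Theta(\alpha_1)=0$. So $\lambda_0=q$, and $\lambda_m>q$ for $m\ge1$.

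\begin{proposition}\label{prop:growth}
We have $\log\lambda_m\ge\frac23m-O(\log m)$.
\end{proposition}
\begin{proof}
Constants in this proof do not depend on $m$. From $|\Theta'|\le\psi'$ and \eqref{eq:limitphases} we get $|\Theta|\le\pi/q$ on $[0,\alpha_m]$ and $|\Theta-\Theta(\beta_m)|\le\pi/p$ on $[\beta_m,\infty)$. Thus
\begin{equation}\label{eq:blocks}
|g|\le1/\sqrt3\ \text{ on }[0,\alpha_m],\qquad|g|\ge\sqrt3\ \text{ on }[\beta_m,\infty).
\end{equation}
In the upper half plane $|F|,|V|\le|P|$, so $\Phi=\log(P/F)$ has nonnegative real part. For real $|x|\ge\alpha_1$ we have $|\Phi(x)|\ge c$. This follows from \eqref{eq:limitphases} up to $\beta_m$, and from \eqref{eq:blocks} beyond. The Poisson formula for $\Re(\Phi/(1+\Phi))$, evaluated at $iy$ with $y\to0$, gives
\begin{equation}\label{eq:psilower}
\psi'(0)\ge c/\alpha_1 .
\end{equation}
It remains to show that $v\alpha_1$ is exponentially small.

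Put $y=x^2/(1-x^2)$, which maps the first quadrant onto the upper half plane. Scale $x$ so that $\alpha_m<1<\beta_m$ and $y(\alpha_m)=-y(\beta_m)=r_*$. Let $r_1\le\dots\le r_{2m}=r_*$ be the moduli of the $y(\alpha_j)$ and $y(\beta_j)$, and let $\nu(r)$ count those which are at most $r$. Define
\[
H(r)=\int_0^\pi\log\Bigl|\frac{P^2}{FV}\Bigr|\,d\theta,\qquad y=re^{i\theta}.
\]
The integrand is at least $\bigl|\log|g|\bigr|$. Computing the coefficient of $\cos\theta$ in $\log|g|$, we find
\begin{equation}\label{eq:Hlower}
H(r)\ge\frac\pi2\sum_j\min\Bigl(\frac r{r_j},\frac{r_j}r\Bigr).
\end{equation}
Let $\iota$ be the indicator of $r>1$, and put $\Psi(r)=\psi(x(r))+\iota\cdot\bigl(n\pi/2-\psi(x(-r))\bigr)$. The Cauchy--Riemann equations give
\[
rH'(r)=2\Psi-\pi\nu-\frac\pi2(1+\iota).
\]
For $r<r_*$ we have $\Psi\le\frac\pi3(\nu+1+\iota)$ by \eqref{eq:limitphases}, so $rH'\le\frac\pi3(1-\nu)$. Integrating from $r_1$ to $r_*$ and using \eqref{eq:Hlower}, we obtain
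\begin{equation}\label{eq:Hlarge}
H(r_1)\ge\frac\pi3\sum_{j\ge2}\Bigl(\frac{r_j}{r_*}+\log\frac{r_*}{r_j}\Bigr)\ge\frac\pi3(2m-1).
\end{equation}

We now bound $H(r_1)$ from above. Let $r_0=\min(1,r_1)$, so that $\alpha_1\le\sqrt{r_0}$. As $r\to0$ we have $H(r)=-\pi\log(v\sqrt r)+o(1)$. The function $\tan\psi$ is an odd Pick function without poles in $[-\alpha_1,\alpha_1]$, so $\tan\psi(x)/x$ increases on $(0,\alpha_1]$. Hence $\Psi(r)\le C\sqrt{r/r_0}$ for $r\le r_0$, and
\[
H(r_1)\le-\pi\log(v\alpha_1)+C+\frac\pi3\log\frac{r_1}{r_0}.
\]
If $r_1\ge4$, compare $g$ at $y=-2$ and $y=2$. By \eqref{eq:blocks},
\[
\sqrt3\,\prod_j\frac{r_j+2}{r_j-2}\ge3 .
\]
So $\sum1/r_j\ge c$, and \eqref{eq:Hlower} gives $r_1\le CH(r_1)$. In all cases, therefore,
\[
-\pi\log(v\alpha_1)\ge H(r_1)-C\log(2+H(r_1)).
\]
Combine this with \eqref{eq:Hlarge}, \eqref{eq:psilower} and \eqref{eq:lambdam}.
\end{proof}

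\subsection{Example: the second pole}
\begin{example}\label{ex:one}
Let $m=1$. On $[0,\infty)$ the function $\psi$ goes from $0$ to $3\pi/2$, and $\Theta$ goes from $0$ to $-\pi/2$. So $e^{i(\psi+\Theta)}$ is a Blaschke product of degree one, and after scaling $\psi+\Theta=2\arctan x$. Now \eqref{eq:limitphases} gives $\alpha_1=\tan(\pi/q)$ and $\beta_1=\cot(\pi/p)$.

At the zero $x=i$ of the Blaschke product we have $g=i$. Therefore
\[
v=\frac{\sin^2(\pi/q)}{\cos^2(\pi/p)}=\frac1{\cosh^2(\ell/2)},\qquad\psi'(0)=2-v,
\]
and $\lambda_1=q(2/v-1)=q\cosh\ell$. This is the eigenvalue of $A$ on the coordinate functions of the hyperboloid model.

In genus two we have $\chi=-2$. The first two poles are $8$ and $40+32\sqrt2$, with residues $-2$ and $-6$.
\end{example}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:path} gives a continuation $G_m$ at a collapse of each degree $2m+1$. There $G$ and $\lambda$ are meromorphic in $r$, so $G_m$ is a Puiseux series in $\lambda-\lambda_m$. The remaining assertions are Propositions~\ref{prop:residue} and~\ref{prop:growth} and Example~\ref{ex:one}.
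\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:holonomic}]
Every continuation of a solution of a linear differential equation is again a solution. It can be unbounded only at the finitely many zeros of the leading coefficient. This contradicts $\lambda_m\to\infty$. Algebraic functions satisfy such equations, and so do generating functions of sequences with a linear recurrence with polynomial coefficients \cite{Stanley}. The Cayley graphs in question are the tessellations $\{4\g,4\g\}$ and $\{2\g,2\g\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:selberg}]
Let the quotient graph have $n_\Sigma$ vertices and adjacency matrix $A_\Sigma$. Contractible closed walks are those which lift to closed walks, so
\[
\mathcal Z'/\mathcal Z=\Tr(\lambda-A_\Sigma)^{-1}-n_\Sigma G,\qquad n_\Sigma\chi=\chi(\Sigma).
\]
The number $\lambda_0=q$ is a simple eigenvalue of $A_\Sigma$. The numbers $\lambda_m>q$, $m\ge1$, are not eigenvalues. Now apply Theorem~\ref{thm:main}.
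\end{proof}

\end{document}
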